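# Counting partial Hadamard matrices of almost linear width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotic number of $n\times d$ matrices with entries $\pm1$ and orthogonal rows whenever $4\mid d$ and $d\ge n^{1+\varepsilon}$. Previous asymptotics required $d$ to be at least of order $n^3$. The answer is the Wishart density at a single point, multiplied by a lattice factor and an explicit correction that becomes visible at $d\asymp n^2$.

## 1. Introduction

A *partial Hadamard matrix* is a matrix $H\in\{\pm1\}^{n\times d}$ with $HH^T=dI$. Let $N(n,d)$ be their number. We assume throughout that $4\mid d$, which is necessary when $n\ge3$. Put
$$A(n,d)=2^{nd+(n-1)^2}(2\pi d)^{-n(n-1)/4}.$$

**Previous results.** De Launey and Levin [2] proved $N\sim A$ for fixed $n$, and their proof covers $d/n^{12}\to\infty$. Canfield extended this to $d/n^4\to\infty$ (unpublished; see [3]). The best previous result is due to Davis [3]: for large $n$ and $d\ge C_0n^3$,
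$$\frac NA=1-\frac1{2d}\binom n3+O\Big(\frac{n^2}d+\frac{n^{5/2}}{d^{3/2}}+\frac{n^6}{d^2}+e^{-cn^2}\Big).$$
He leaves the asymptotics open for all exponents below $3$. Kuperberg, Lovett and Peled [4] count the closely related orthogonal arrays in a polynomial range with an unspecified exponent. Existence is known much further: Young [10] constructs matrices with $d-O(d^{3/4})$ rows.

**New result.** We settle the counting problem for every exponent above $1$. Condition an $n\times n$ Wishart matrix with $d$ degrees of freedom to have all diagonal entries equal to $d$. The density at zero of its off-diagonal entries is
$$w(n,d)=(\pi d^2)^{-n(n-1)/4}\prod_{k=1}^{n-1}\frac{\Gamma(d/2)}{\Gamma((d-k)/2)}.$$

**Theorem 1.** Fix $\varepsilon>0$. For all sufficiently large $d$ divisible by $4$, and all $n$ with $n^{1+\varepsilon}\le d$,
$$N(n,d)=2^{nd+(n-1)^2}\,w(n,d)\,\exp\Big(\sum_{k=1}^{n-1}\frac{k}{2(d-k)}+O_\varepsilon\Big(\frac{n^2}{d^2}\Big)\Big).\tag{1}$$

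By Stirling's formula, (1) is equivalent to
$$\frac NA=\Big(1+O_\varepsilon\Big(\frac{n^2}{d^2}\Big)\Big)\prod_{k=1}^{n-1}\Big(1-\frac kd\Big)^{-(d-k-1)/2}\exp\Big(-\frac k2+\frac k{2(d-k)}\Big).\tag{2}$$
Expanding these formulas gives the following.

**Corollary 2.**

1. If $d/n^3\to c\in(0,\infty)$, then $N/A\to e^{-1/(12c)}$.
2. If $d/n^2\to c\in(0,\infty)$, then $N/(2^{nd+(n-1)^2}w)\to e^{1/(4c)}$.
3. If $d/n^{5/3}\to\infty$, then $N\sim A\exp\big(-\frac{n^3}{12d}+\frac{n^2}{8d}-\frac{n^4}{48d^2}\big)$.

The theorem fails at linear width. If $d$ is a power of two and $2n\le d\le\frac15n\log_2n$, the formula tends to $0$, whereas $N\ge1$ by Sylvester's construction. We do not locate the breakdown within the range $d=n^{1+o(1)}$.

**Method.** Rácz and Richey [8] resolve the Wishart–GOE critical window by expanding the logarithm of a density ratio in polynomial statistics and evaluating the surviving terms with a Gaussian limit law. Their constant term $-n^3/(12d)$ reappears in Corollary 2. Like them, we make a comparison with the Wishart density: we expand, one row at a time, the ratio between the sign model and the Wishart model.

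Section 2 gives the expansion. Sections 3 and 4 show that it applies to almost every partial Hadamard matrix. Section 5 proves the Gaussian limit law, and Section 6 evaluates the ratio.

We borrow several ideas:

- expansion around a variance-matched Gaussian, from Opper, Paquet and Winther [7];
- iterated Gaussian integration by parts, from Nourdin and Peccati [6];
- bounds on graph sums through edge connectivity, from Mingo and Speicher [5];
- separate treatment of sparse and arithmetically structured vectors, from Rudelson and Vershynin [9].

**Conventions.** Put $\delta=\varepsilon/(1+\varepsilon)$, so that $n\le d^{1-\delta}$. We always take $d$ large. Constants may depend on $\delta$ and on fixed expansion orders, moments and graphs. A quantity is *negligible* if it is $O(d^{-M})$ for every $M$. We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms, and $\circ$ for the entrywise product. Graphs may have multiple edges but no loops.

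Besides Wick's formula and Gaussian hypercontractivity, we use three standard facts.

- **(F1)** (Caffarelli [1].) A probability density proportional to $e^{-W}$ on a convex set, with $\nabla^2W\succeq cI$, is the image of a standard Gaussian under a $c^{-1/2}$-Lipschitz map. Hence Lipschitz functions have Gaussian tails, and $\|F-\mathbb EF\|_{L^p}\le C_pc^{-1/2}\|\nabla F\|_{L^p}$.
- **(F2)** (Prékopa.) Marginals of log-concave functions are log-concave.
- **(F3)** (Nash-Williams, Tutte.) A graph has two edge-disjoint spanning trees if every partition of its vertices into $p$ parts has at least $2p-2$ crossing edges.

## 2. A Gaussian expansion

Let $0<\tau\le2d^{-\delta}$, and set
$$s=1-\tau,\qquad a=d^{-\delta/4},\qquad \kappa=s^{-1/2}e^{-\tau/2}\ge1,\qquad F(y)=\kappa^{-1}e^{y^2/(2s)+\mathrm iy}.$$
For $y\sim\mathcal N(0,s\tau)$, a Gaussian integral gives $\mathbb EF(y+h)=e^{h^2/(2s^2)+\mathrm ih/s}$. Define $u_m$ by
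$$\sum_m u_m\frac{h^m}{m!}=e^{h^2/(2s^2)}\big(\cos(h/s)+\sin(h/s)\big).$$
Then $\operatorname{Re}F$ and $\operatorname{Im}F$ are the even and odd parts of $\sum_m u_m{:}y^m{:}/m!$, where ${:}y^m{:}$ is the Wick power for variance $s\tau$. We have
$$u_0=1,\quad u_1=1/s,\quad u_2=0,\quad u_4=-2/s^4,\quad |u_m|\le C^m\sqrt{m!}.\tag{3}$$

Fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put
$$f(y)=\chi(y/a)(\operatorname{Re}F(y)-1),\qquad \psi(y)=\chi(y/a)\operatorname{Im}F(y).$$
Taylor's theorem gives $|f^{(m)}|\le C_ma^{4-m}$ and $|\psi^{(m)}|\le C_ma^{-m}$.

Call a symmetric $d\times d$ matrix $K$ *admissible* if $0\preceq K\preceq I$ and all its diagonal entries equal such a $\tau$. Write
$$B=K-\tau I,\qquad T(K)=\sum_{j,l}B_{jl}^4,\qquad \beta(K)=\max_{j,l}|B_{jl}|.$$
For $y\sim\mathcal N(0,\Sigma)$ with $\Sigma=sK$, and $S\subset[d]$ of bounded even size, define
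$$Z(t)=\mathbb E\prod_j(1+tf(y_j)),\qquad Z_S(t)=\mathbb E\prod_{j\in S}\psi(y_j)\prod_{j\notin S}(1+tf(y_j)).$$
All estimates in this section are uniform over admissible $K$.

**Lemma 3.** For fixed $\ell$, the functions $\log Z$ and $Z_S/Z$ differ on $[0,1]$ from their degree-$\ell$ Taylor polynomials at $0$ by $O(da^{2\ell})$.

*Proof.* Put $V_t=\log(1+tf)$ and $X=\sum_jV_t(y_j)$. Let $\langle\cdot\rangle_t$ denote expectation after reweighting by $e^X$. Both $Z_S/Z$ and each of the $d$ summands of $(\log Z)'$ have the form $\langle\Phi\rangle_t$, where
$$\Phi=\prod_{j\in S}\varphi_t(y_j),\qquad \varphi_t=\frac{\varphi}{1+tf},\qquad \varphi\in\{\psi,f\},$$
and $S$ is a singleton in the second case. It suffices to show that $\langle\Phi\rangle_t$ is a polynomial in $t$ of degree at most $\ell$, up to an error $O((ta^2)^{\ell+1})$.

With $y'$ an independent copy of $y$, define
$$\mathcal T\Phi(y)=\int_0^1\mathbb E_{y'}\Big[\nabla X(y)^T\Sigma\,(\nabla\Phi)\big(\omega y+\sqrt{1-\omega^2}\,y'\big)\Big]d\omega.$$
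The Gaussian covariance identity says $\operatorname{Cov}(e^X,\Phi)=\mathbb E[e^X\mathcal T\Phi]$. Iterating it gives
$$\langle\Phi\rangle_t=\sum_{i=0}^{\ell}\mathbb E\,\mathcal T^i\Phi+\langle\mathcal T^{\ell+1}\Phi\rangle_t.\tag{4}$$

By the product rule, $\mathcal T^i\Phi$ is a bounded linear combination of averages of *forest sums*. Each forest has root set $S$ and $i$ other vertices, whose labels are summed over $[d]$. Each edge carries an entry of $\Sigma$. A vertex $v$ with label $j$ and $c$ children carries $\varphi_t^{(c)}(y^v_j)$ if it is a root, and $V_t^{(c+1)}(y^v_j)$ otherwise. Here $y^v$ is a linear combination of $y$ and independent copies of $y$, with squared coefficients summing to $1$.

We bound such sums while allowing a different function at each vertex. At a non-root, an even function $V$ has *size* $w$ if $|V^{(m)}|\le C_mwa^{2-m}$ for all $m$. At a root, $\varphi$ has size $w$ if $|\varphi^{(m)}|\le C_mwa^{-m}$ for all $m$.

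*Claim.* With or without the reweighting, each $L^p$ norm of a forest sum is at most a constant times the product of the sizes.

Express everything in terms of standard Gaussian vectors. Their joint law, reweighted or not, is even and satisfies (F1) with constant $1/2$. For a non-root $v$ with children $v_1,\dots,v_c$, define the vectors
$$\xi_v=V^{(c+1)}(y^v)\circ m_{v_1}\circ\dots\circ m_{v_c},\qquad m_v=\Sigma\xi_v.$$
Let $w_v$ be the product of the sizes in the subtree at $v$. We show by induction that $m_v$ is an odd function of the Gaussians and that, in every $L^p$,
$$|m_v|_\infty=O(aw_v),\qquad \|Dm_v\|=O(w_v).$$
Oddness holds because $V^{(c+1)}$ has parity $c+1$. The product rule, Hölder's inequality and the induction hypothesis give $\|D\xi_v\|=O(w_v)$, and hence the second bound. Each coordinate $m_{v,j}$ has mean zero. Its gradient has norm at most $|\Sigma e_j|\,\|D\xi_v\|\le\sqrt\tau\,\|D\xi_v\|$. By (F1), the $L^p$ norm of $|m_v|_\infty$ is therefore $O(d^{1/p}\sqrt\tau\,w_v)$. This is $O(aw_v)$ for large $p$, and hence for all $p$. Multiplying the factors at the roots proves the claim.

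Since $V_t$ has size $ta^2$, the last term of (4) is $O((ta^2)^{\ell+1})$. For $b\ge1$, both $\partial_t^bV_t$ and $\partial_t^b\varphi_t$ have size $a^{2b}$. Thus the $(\ell+1)$-st $t$-derivative of every other term of (4) is $O(a^{2(\ell+1)})$. Taylor's theorem finishes the proof. ∎

A *closed diagram* is a connected graph whose degrees are all even and at least $4$. An *$S$-diagram* is a graph in which:

- the vertices of $S$, called roots, have odd degree;
- all other vertices have even degree at least $4$;
- every component contains a root.

For a graph $G$ with vertices in $[d]$, let $B^G$ be the product of $B_{jl}$ over its edges. Let $e(G)$ be its number of edges, and $G!$ the product of the factorials of its edge multiplicities.

**Lemma 4.** For every fixed $M$, up to errors $O(d^{-M})$,
$$\log Z(1)=\sum_{G\text{ closed}}\gamma_GB^G,\qquad \frac{Z_S(1)}{Z(1)}=\sum_{G\text{ an $S$-diagram}}\gamma_GB^G.\tag{5}$$
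The sums involve only diagrams with boundedly many edges. The coefficients are $O(1)$ and, for the given $M$, depend only on $\tau$ and the isomorphism type of $G$. A single edge has coefficient $1/s$. Also, for fixed $i$ and sufficiently large fixed $m_0$,
$$[t^i]Z(t)=\sum_G\frac{(sB)^G}{G!}\prod_{j\in G}u_{\deg j}+O(d^{-M}),\tag{6}$$
where $G$ ranges over graphs with $i$ vertices in $[d]$ and all degrees even and in $[4,m_0]$.

*Proof.* Apply Lemma 3 with $\ell$ large. Each Taylor coefficient is a sum of $O(d^\ell)$ products of expectations, involving boundedly many factors $f(y_j)$ and $\psi(y_j)$.

Replace $f$ and $\psi$ by the Wick series of $\operatorname{Re}F-1$ and $\operatorname{Im}F$, truncated at degree $m_0$. Removing the cutoff has negligible cost in $L^p$, because $a^2/\tau\ge d^{\delta/2}/2$. By (3) and hypercontractivity, truncation costs $O((C_p\sqrt\tau)^{m_0})$. For large $m_0$, the total error is $O(d^{-M})$.

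Wick's formula and $u_2=0$ now give (6), together with the analogous formula for $Z_S$, in which the roots have odd degree. Treat the entries of $B$ as indeterminates. Taking the logarithm or the quotient preserves the degree conditions.

To compute the coefficient of $B^G$, set all entries outside $G$ to zero. Only the vertices of $G$ then contribute, so the coefficient is bounded and depends only on the type. Moreover, $Z$ and $Z_S$ then factor over the components of $G$. Thus only connected graphs occur in $\log Z$, and components without roots cancel in $Z_S/Z$. A single edge has coefficient $u_1^2s=1/s$. ∎

**Lemma 5.** We have $|\log Z(1)|\le C(1+T(K))$. For $j\ne l$, we have $|Z_{\{j,l\}}(1)/Z(1)|\le C(\beta(K)+d^{-10})$.

*Proof.* For an abstract diagram $\Gamma$, let $t_\Gamma$ be the sum of $\prod_{\text{edges}}B$ over all labellings of its non-roots, not necessarily injective. By inclusion–exclusion, the sums in (5) are bounded linear combinations of such $t_\Gamma$. Indeed, identifying vertices either produces another diagram or creates a loop, and loops contribute zero.

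It therefore suffices to prove $|t_\Gamma|\le T$ for closed diagrams and $|t_\Gamma|\le\beta$ for diagrams with two roots. Note that $\|B\|\le1$, so $B\circ B$ has row sums at most $1$.

*Closed, 4-edge-connected diagrams.* Remove two edges. By (F3), the remainder contains two disjoint spanning trees. Add one removed edge to each tree, bound all unused factors by $1$, and apply Cauchy–Schwarz. Each resulting sum has weights $B\circ B$ on a connected graph with one cycle. Summing out the leaves bounds it by $\operatorname{tr}(B\circ B)^m$ for some $m\ge2$. This is at most $\operatorname{tr}(B\circ B)^2=T$.

*Minimal 2-edge cuts.* Every set of non-roots has an even number of boundary edges. Let $X$ be an inclusion-minimal set of non-roots with exactly two. Call their endpoints in $X$ the terminals; these may coincide. Let $R_X$ be the matrix, indexed by the two terminal labels, obtained by summing the weight of $\Gamma[X]$ over the other labels. It is diagonal if the terminals coincide. We claim that
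$$\|R_X\|\le\beta,\qquad \|R_X\|_F^2\le T.\tag{7}$$

We have $|X|\ge2$, and every nonempty proper subset of $X$ has at least four boundary edges in $\Gamma$. Hence a partition of $X$ into $p\ge2$ parts has at least $2p-1$ crossing edges. By (F3), $\Gamma[X]$ contains two disjoint spanning trees and one more edge. Bound that edge by $\beta$ and apply Cauchy–Schwarz to the trees. This bounds all absolute row and column sums of $R_X$ by $\beta$.

Next, $\|R_X\|_F^2$ is the graph sum of two copies of $\Gamma[X]$ glued at their terminals. A cut of $\Gamma[X]$ has at least three edges, and at least four unless it separates the terminals. So the glued graph is 4-edge-connected, and the first case proves (7).

*Other closed diagrams.* There are disjoint minimal sets $X,X'$, one on each side of a 2-edge cut. Follow an Euler tour, which enters each of them exactly once. At a vertex outside $X\cup X'$, give each visit its own label. Enforce equality between the labels of successive visits using $\mathbf 1_{j=j'}=\mathbb E\,\epsilon_j\epsilon_{j'}$, with a fresh vector of independent signs each time. This gives
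$$t_\Gamma=\mathbb E\operatorname{tr}(R_XY_1R_{X'}Y_2),$$
where $Y_1,Y_2$ are products of copies of $B$ and diagonal sign matrices. Thus $|t_\Gamma|\le\|R_X\|_F\|R_{X'}\|_F\le T$.

*Two roots.* Such a diagram is connected and has an Euler trail between the roots. If a minimal set $X$ exists, the same device gives $t_\Gamma=\mathbb E(Y_1R_XY_2)_{jl}$, and (7) applies. If there are no non-roots, the bound is immediate. Otherwise, merging the roots and discarding the edges between them gives a 4-edge-connected graph. Two spanning trees and one extra edge then give $|t_\Gamma|\le\beta$ as above. ∎

## 3. Adding one row

Let $\mathcal H_k$ be the set of $k\times d$ partial Hadamard matrices, and put $N_k=|\mathcal H_k|$, with $N_0=1$. For $1\le k\le n$ and $H\in\mathcal H_k$ with rows $h_i$, write
$$\alpha=k/d,\qquad P=H^TH/d,\qquad \nu_H(g)=2^{-d}\sum_{x\in\{\pm1\}^d:\,Hx=0}g(x).$$
The projection $P$ is admissible with $\tau=\alpha$. Also,
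$$N_{k+1}=2^d\sum_{H\in\mathcal H_k}\nu_H(1).$$

Let $\Lambda=\{\theta\in\frac\pi2\mathbb Z^k:\sum_i\theta_i\in\pi\mathbb Z\}$ and $\mathbb T=\mathbb R^k/\Lambda$. Then $|\mathbb T|=2(\pi/2)^k$ and $H^T\Lambda\subset\pi\mathbb Z^d$. Two rows of $H$ differ in $d/2$ places, so for every sign vector $x$, the coordinates of $Hx$ are even and congruent modulo $4$. Hence $e^{\mathrm i\theta\cdot Hx}$ is a character of $\mathbb T$. With $\epsilon$ a uniform sign, it follows that
$$\nu_H\Big(\prod_jg_j(x_j)\Big)=\frac1{|\mathbb T|}\int_{\mathbb T}\prod_j\mathbb E\big[g_j(\epsilon)e^{\mathrm i\epsilon(H^T\theta)_j}\big]\,d\theta.\tag{8}$$

### Defects

The integrand in (8) may have peaks away from $0$. The following definitions measure how many there can be. Put
$$\rho=(\log d)^{-3},\qquad \mu=\sqrt d\,(\log d)^{-4},\qquad [\![y]\!]=\operatorname{dist}(y,\pi\mathbb Z^d).$$
Call $H$ *tame* if $[\![H^T\theta]\!]\le\mu$ implies that every $\theta_i$ is within $\rho$ of $\frac\pi2\mathbb Z$.

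Call $S\subset[d]$ *small* if $|S|\le d/\log^4d$. For $0\le i<k$, let $\mathcal L_i$ be the list consisting of:

- a fixed $\frac12$-net, of size at most $5^{|S|}$, of the unit sphere of $\mathbb R^S$, for each small $S$;
- the vectors $\sin(2\sum_{i'\le i}\theta_{i'}h_{i'})$ for $\theta\in(d^{-2}\mathbb Z\cap[-\pi,\pi])^i$, normalized to unit length when nonzero.

Sine is applied entrywise. The list has a fixed index set of size $\exp(O(d/\log^3d))$, and its members depend only on the first $i$ rows.

A *defect* is a unit vector $\theta\in\mathbb R^k$ such that, for some $i$ and some $z\in\mathcal L_i$,
$$\operatorname{supp}\theta\subset(i,k],\qquad |\langle H^T\theta,z\rangle|\ge\sqrt d/\log d.$$
Let $r(H)$ be the largest size of an orthonormal set of defects. Call $H$ *regular* if it is tame and $r(H)=0$. Deleting the last row preserves tameness and does not increase $r$.

**Lemma 6.** There is a subspace $\mathcal U\subset\mathbb R^k$ of dimension at most $2r(H)\log d$ such that every $\eta\perp\mathcal U$ satisfies the following.

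(a) For small $S$, $|(H^T\eta)_S|\le C(\log d)^{-1/2}|H^T\eta|$.

(b) If $|\eta|_\infty\le2\rho$ and $[\![H^T\eta]\!]\le2\mu$, then $|\eta|\le\rho$.

*Proof.* For each dyadic interval, intersected with $[k]$, choose a maximal orthonormal set of defects supported in it. Let $\mathcal U$ be the span of all these vectors. Each of the at most $2\log d$ dyadic levels contributes at most $r(H)$ vectors.

If $\eta\perp\mathcal U$, no nonzero dyadic restriction of $\eta$ is a multiple of a defect. Split $(i,k]$ into at most $2\log d$ dyadic intervals and put $y=H^T\eta_{(i,k]}$. Since $|y|=\sqrt d\,|\eta_{(i,k]}|$, Cauchy–Schwarz gives
$$|\langle y,z\rangle|\le\sqrt{2/\log d}\;|y|\qquad(z\in\mathcal L_i).\tag{9}$$
The nets then give $|y_S|\le C(\log d)^{-1/2}|y|$ for small $S$. Taking $i=0$ proves (a).

Suppose (b) fails. Take the largest $i$ with $|\eta_{(i,k]}|>\rho$. Then $\rho\sqrt d<|y|\le3\rho\sqrt d$, so $S=\{j:|y_j|>1/2\}$ is small. Consequently,
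$$\langle y,\sin2y\rangle\ge|y|^2-3|y_S|^2=(1-o(1))|y|^2.$$
Round $-\eta_{[1,i]}$ to a grid point $\theta$, and put $z_0=\sin(2H^T\theta)$. Since $[\![H^T\eta]\!]\le2\mu$, we have $|z_0-\sin2y|\le5\mu=o(|y|)$. Hence $\langle y,z_0\rangle\ge(1-o(1))|y|^2$ and $|z_0|\le3|y|$. This contradicts (9). ∎

### Comparison with a log-concave integral

Fix a smooth, even, $\pi$-periodic function $U$ such that $U=-\log\cos$ on $[-\frac32,\frac32]$ and $2\le U\le-\log|\cos|$ on $[\frac32,\pi-\frac32]$. Then $|\cos|\le e^{-U}$ and $U(y)\ge\frac12\operatorname{dist}(y,\pi\mathbb Z)^2$.

With the notation of Section 2, define $U_\tau$ by
$$e^{-U_\tau(y)}=\kappa e^{-y^2/(2s)}(1+f(y)).$$
This function is even, equals $-\log\cos$ on $[-a,a]$, and satisfies
$$\tfrac12\le U_\tau''\le2,\qquad U_\tau\le U\ \text{ on }[-\tfrac85,\tfrac85].\tag{10}$$
To check the last inequality, note that for $a\le|y|\le\frac32$ we have $\operatorname{Re}F\le e^{\tau y^2/(2s)-y^4/12}\le1$, so $1+f\ge\operatorname{Re}F$. For $\frac32\le|y|\le\frac85$, we have $U_\tau\le y^2/(2s)<2$.

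Let $c\in[\frac12,1]^d$, and let $u\sim\mathcal N(0,\Xi)$ with $\|\Xi\|\le4d^{-\delta}$. Writing $y=H^T\theta+u$, define
$$\mathcal I=\frac1{|\mathbb T|}\mathbb E_u\int_{\mathbb T}e^{-\sum c_jU(y_j)}d\theta,\qquad \mathcal I_0=\frac1{|\mathbb T|}\mathbb E_u\int_{\mathbb R^k}e^{-\sum c_jU_\tau(y_j)}d\theta.$$

**Lemma 7.** If $H$ is tame, then $\mathcal I\le\Delta\mathcal I_0$, where $\Delta=5\exp(2r(H)\log^2d)$. If $H$ is regular and $\Xi=0$, all but a negligible fraction of each integral comes from $\mathcal B=\{\theta:|H^T\theta|_\infty\le a\}$.

*Proof.* Let $\mathcal D=\{\theta:[\![H^T\theta]\!]\le\mu\}$. The part of $\mathcal I$ where $|u|>\mu/2$ or $\theta\notin\mathcal D$ is at most $2e^{-\mu^2/16}$. On the other hand, $U_\tau(y)\le y^2$ and Jensen's inequality give $\mathcal I_0\ge\exp(-Cd^{1-\delta}\log d)$. So this part is a negligible multiple of $\mathcal I_0$.

By tameness, $\mathcal D/\Lambda$ lies in two cubes of side $2\rho$, centred at the two points of $\frac\pi2\mathbb Z^k/\Lambda$. Slice each cube by translates of $\mathcal U^\perp$. If a slice contains $\theta_0\in\mathcal D$, then by Lemma 6(b), its intersection with $\mathcal D$ lies within distance $\rho$ of $\theta_0$.

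Write $u=\Xi^{1/2}g$ with $g$ standard Gaussian. Consider the integrand, including the density of $g$, on the convex set
$$\theta\in\theta_0+\mathcal U^\perp,\qquad |\theta-\theta_0|\le\rho,\qquad |u|\le\mu/2.\tag{11}$$
There $[\![y]\!]\le2\rho\sqrt d$, so $U''(y_j)\ge1$ outside a small set $S$. In a direction $(\eta,g')$, put $y'=H^T\eta+\Xi^{1/2}g'$. By Lemma 6(a), the Hessian of minus the log-density is at least
$$\tfrac12|y'|^2-C|y'_S|^2+|g'|^2\ge\tfrac15\big(|H^T\eta|^2+|g'|^2\big).$$
In this norm, each $y_j$ is $O(d^{-\delta/2})$-Lipschitz. By (F1), on at least half of the mass of (11), every $y_j$ is within $1/50$ of its mean. Choose $w\in\pi\mathbb Z^d$ nearest to the vector of means. On this part of the mass, (10) gives $U(y_j)\ge U_\tau(y_j-w_j)$ for every $j$.

For $z\in\mathbb R^d$, define
$$\mathcal J(z)=\mathbb E_u\int_{\mathcal U^\perp}\exp\Big(-\sum_jc_jU_\tau\big((z+H^T\eta+u)_j\big)\Big)d\eta.$$
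By (F2), $\mathcal J$ is even and log-concave, so it is largest at $0$. The integral over (11) is therefore at most $2\mathcal J(H^T\theta_0-w)\le2\mathcal J(0)$.

Symmetry, Jensen's inequality and $U_\tau''\le2$ also give $\mathcal J(z)\ge e^{-|z|^2}\mathcal J(0)$. With $r'=\dim\mathcal U$, it follows that
$$|\mathbb T|\,\mathcal I_0=\int_{\mathcal U}\mathcal J(H^Tt)\,dt\ge(\pi/d)^{r'/2}\mathcal J(0).$$
The slices of each cube are indexed by a subset of $\mathcal U$ of volume at most $(2\sqrt k)^{r'}$. Hence $\mathcal I\le5d^{r'}\mathcal I_0\le\Delta\mathcal I_0$.

Now let $H$ be regular, so that $\mathcal U=0$. The cube centred at $\lambda\notin\Lambda$ misses $\mathcal D$. Indeed, if $\lambda+\eta\in\mathcal D$, then Lemma 6(b) applied to $2\eta$ gives $|\eta|\le\rho$. This is impossible because $H^T\lambda\in(\frac\pi2+\pi\mathbb Z)^d$.

In the other cube take $\theta_0=0$. All means vanish by symmetry, and (F1) bounds the fraction of the mass of (11) outside $\mathcal B$ by $2d\,e^{-c'a^2/\alpha}$. This is negligible. The same bound applies to $\mathcal I_0$. ∎

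We can evaluate $\mathcal I_0$ in terms of $Z$. Suppose $K=P+K'$ is admissible, $PK'=0$ and $\|K'\|\le2\alpha$. Take $c_j=1$ and $\Xi=sK'(I-K')^{-1}$. Then $|y|^2=d|\theta|^2+|u|^2$, and the factor $e^{-|y|^2/(2s)}$ turns the law of $y$ into $\mathcal N(0,sK)$. Thus
$$\mathcal I_0=|\mathbb T|^{-1}\kappa^d(2\pi s/d)^{k/2}\det(I-K')^{1/2}\,Z(1).\tag{12}$$
For $K=P$, this equals $Q_kZ(1)$, where
$$Q_k=2^{2k-1}(2\pi d)^{-k/2}(1-\alpha)^{-(d-k)/2}e^{-k/2}\ge d^{-k}.$$
We also set $Q_0=1$.

**Corollary 8.** Let $H$ be regular, take $K=P$, and put $x_S=\prod_{j\in S}x_j$. Up to negligible errors,
$$\frac{\nu_H(1)}{Q_kZ(1)}=1,\qquad \frac{\nu_H(x_S)}{\nu_H(1)}=\mathrm i^{|S|}\frac{Z_S(1)}{Z(1)}.$$

*Proof.* The integrand in (8) is $\prod_{j\in S}\mathrm i\sin y_j\prod_{j\notin S}\cos y_j$. On $\mathcal B$, it equals
$$\mathrm i^{|S|}\kappa^de^{-|y|^2/(2s)}\prod_{j\in S}\psi(y_j)\prod_{j\notin S}(1+f(y_j)).$$
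These two functions are bounded in absolute value by constants times $e^{-\sum U(y_j)}$ and $e^{-\sum U_\alpha(y_j)}$, respectively. Apply Lemma 7 and the computation giving (12). ∎

## 4. Almost all partial Hadamard matrices are regular

A rare matrix might have unusually many extensions. By Lemmas 5 and 7, this gain is controlled by $r(H)$ and $T(H):=T(P)$. The next estimate lets us track both.

**Lemma 9.** There is a constant $L\ge1$ with the following property. Let $H\in\mathcal H_k$ be tame, and put $B=P-\alpha I$ and $J=B\circ B\circ B$. For $b\in\mathbb R^d$ and $0\le\lambda\le1/20$,
$$\nu_H\big(e^{\lambda x^TJx+\langle b,x\rangle}\big)\le\Delta Q_k\,e^{L(1+T(H)+|b|^2)}.$$

*Proof.* Write $T=T(H)$.

*Linear weights.* Since $U$ is bounded and $\sin^2y\le2U(y)$,
$$\big|\mathbb Ee^{b_j\epsilon+\mathrm i\epsilon y}\big|=\cosh b_j\,\big(\cos^2y+\tanh^2b_j\sin^2y\big)^{1/2}\le e^{b_j^2/2-(1-C_0b_j^2)U(y)}.$$
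At coordinates with $C_0b_j^2>1/2$, bound $e^{b_jx_j}$ by $e^{Cb_j^2}$ and replace $b_j$ by zero. Apply (8) and Lemma 7 with $c_j=1-C_0b_j^2$, $\Xi=0$ and $\tau=\alpha$.

The derivative $-\partial_{c_j}\log\mathcal I_0$ is a mean of $U_\alpha(y_j)\le y_j^2$, so it is $O(1)$ by symmetry and (F1). Replacing every $c_j$ by $1$ therefore costs a factor $e^{C|b|^2}$. Now (12) and Lemma 5 give
$$\nu_H(e^{\langle b,x\rangle})\le\Delta Q_ke^{C(1+T+|b|^2)}.\tag{13}$$

*Quadratic weights.* Put $\Pi=I-P$. The matrix $\Pi\circ\Pi=(1-\alpha)^2I+B\circ B$ has row sums $1-\alpha$, and its inverse has norm at most $2$ on both $\ell^2$ and $\ell^\infty$. Define $w$ and $E$ by
$$(\Pi\circ\Pi)w=-\operatorname{diag}(\Pi J\Pi),\qquad E=\Pi(J+\operatorname{diag}w)\Pi.$$
Then $E$ has zero diagonal. Since $\|J\|\le\alpha^2$ and $\|J\|_F^2\le T$, we have $\|E\|\le3\alpha^2$ and $\|E\|_F^2\le9T$. Summing the equations for $w$ gives $(1-\alpha)\sum_j w_j=\operatorname{tr}(PJ)=T\ge0$. Hence $x^TJx\le x^TEx$ for sign vectors $x\in\ker H$.

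Take $K'=\alpha\Pi-(1-\alpha)E$. Then $K=P+K'$ is admissible with $s=(1-\alpha)^2$. Its off-diagonal part is $(1-\alpha)(B-E)$, so $T(K)\le CT$. For $\Xi$ as in (12) and sign vectors $x\in\ker H$,
$$x^T\Xi x=\alpha(d-k)-(1-\alpha)\,x^TE(I+E)^{-1}x.$$
Use $e^{-x^T\Xi x/2}=\mathbb E_ue^{\mathrm i\langle u,x\rangle}$, followed by (8), Lemma 7 and (12). This yields
$$\nu_H(e^{-x^T\Xi x/2})\le\Delta Q_k\,e^{-\alpha(d-k)/2}\det(I+E)^{1/2}Z(1).$$
Since $\det(I+E)\le e^{\operatorname{tr}E}=1$, Lemma 5 gives
$$\nu_H\Big(e^{\frac{1-\alpha}2x^TE(I+E)^{-1}x}\Big)\le\Delta Q_ke^{C(1+T)}.\tag{14}$$

Also, averaging (13) at $b+Eg$ over a standard Gaussian $g$, and using $\|E\|=o(1)$, gives
$$\nu_H\big(e^{|Ex|^2/2+\langle b,x\rangle}\big)\le\Delta Q_ke^{C(1+T+|b|^2)}.\tag{15}$$
Finally, $E\preceq E(I+E)^{-1}+2E^2$. Combine (14) and (15) by Hölder's inequality with weights $p=2\lambda/(1-\alpha)\le1/2$ and $1-p$. ∎

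**Proposition 10.** Let $1\le m\le n$, and suppose that
$$N_{k+1}\ge2^{d-1}Q_kN_k\qquad(0\le k<m).\tag{16}$$
Then a uniform element of $\mathcal H_m$ is regular with probability at least $1-\exp(-cd/\log^2d)$.

*Proof.* *Tameness.* Suppose $[\![H^T\theta]\!]\le\mu$ and $\operatorname{dist}(\theta_i,\frac\pi2\mathbb Z)>\rho$. Reduce the other coordinates modulo $2\pi$, round them to $d^{-2}\mathbb Z$, and put $y=\sum_{i'\ne i}\theta_{i'}h_{i'}$. Then
$$|\sin2y+\sin(2\theta_i)h_i|\le3\mu,\qquad |\sin2\theta_i|\ge\rho.$$
So, up to an overall sign, $h_i$ agrees with $\operatorname{sign}(\sin2y)$ outside at most $9d/\log^2d$ positions.

Choose $i$, the other rows, the grid point, the sign and these positions. This shows that at most $N_{m-1}e^{o(d)}$ matrices are not tame. By (16), this is at most $2^{-d/2}N_m$.

*A weighted count.* Fix $r\ge1$. For each $i$, let $b_i\in\mathbb R^d$ be any function of $h_1,\dots,h_{i-1}$. Define
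$$\Omega_k=\sum_{\substack{H\in\mathcal H_k\text{ tame}\\ r(H)\le r}}\exp\Big(L(m-k)T(H)+\sum_{i\le k}\big(\langle b_i,h_i\rangle-L|b_i|^2\big)\Big),\qquad \Omega_0=1.$$
Appending a row $x$ adds $x_jx_l/d$ to $B_{jl}$ for $j\ne l$. Expand the fourth powers, using $\|B\|_F^2\le k$ and $x^TBx=-k$. This gives
$$T(H,x)\le T(H)+\frac4d\,x^TJx+\frac{7n}{d^2}.$$
Apply Lemma 9 with $\lambda=4L(m-k-1)/d=o(1)$. The factor $e^{LT(H)}$ is absorbed by the change from $m-k-1$ to $m-k$, so
$$\Omega_{k+1}\le2^dQ_k\,e^{3r\log^2d}\,\Omega_k.$$
The case $k=0$ follows directly from $\cosh t\le e^{t^2/2}$. Together with (16), this gives
$$\Omega_m\le N_m\exp(4nr\log^2d).\tag{17}$$

*Defects.* Let $H\in\mathcal H_m$ be tame with $r(H)=r$. Choose orthonormal defects $\theta^1,\dots,\theta^r$, with corresponding vectors $z^p\in\mathcal L_{i_p}$ and with signs making $\langle H^T\theta^p,z^p\rangle$ positive. Round each $\theta^p$ towards zero to obtain $\tilde\theta^p\in d^{-2}\mathbb Z^m$.

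Record the $i_p$, the $\tilde\theta^p$ and the list indices of the $z^p$. There are $\exp(O(rd/\log^3d))$ possible records. For a fixed record, put
$$b_i=t\sum_p\tilde\theta^p_iz^p,\qquad t=\frac{\sqrt d}{16L\log d}.$$
The support condition makes $b_i$ a function of the earlier rows. For every matrix with this record, the defect inequality and orthonormality give
$$\sum_i\langle b_i,h_i\rangle\ge\frac{tr\sqrt d}{2\log d},\qquad \sum_i|b_i|^2\le4t^2r.$$
Each such matrix therefore contributes at least $\exp(rd/(64L\log^2d))$ to $\Omega_m$. Apply (17), and sum over the records and over $r\ge1$. Since $n\le d^{1-\delta}$, the result follows. ∎

## 5. Inner products of columns

Let $H$ be uniform in $\mathcal H_k$, where $1\le k\le n$. For $j\ne l$, put $W_{jl}=k^{-1/2}\sum_ih_{ij}h_{il}$, so that $P_{jl}=(\sqrt k/d)W_{jl}$. For a fixed graph $G$, write $\mathfrak m(G)=\mathbb EW^G$.

**Proposition 11.** Suppose that $H$ is regular except with negligible probability. Then every fixed moment of $W_{jl}$ is $O(1)$. If $e(G)$ is odd, then $\mathfrak m(G)=O(k^{-1/2})$. If $e(G)$ is even, then
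$$\mathfrak m(G)=\mathbb E\,\widetilde W^G+O(1/k),$$
where the $\widetilde W_{jl}$, $j<l$, are independent $\mathcal N(0,1-\alpha)$ variables.

*Proof.* The case $k=1$ is trivial. Otherwise, let $x$ be the last row and $H'$ the other rows. For an edge $e=\{j,l\}$, write $W_e=W'_e+x_e/\sqrt k$.

Given $H'$, the row $x$ is uniform among the sign vectors in $\ker H'$. Outside an event of negligible probability, $H'$ is regular, and Corollary 8 then applies to $c_S:=\mathbb E[x_S\mid H']$. All quantities below are polynomially bounded in $d$, so we may ignore this event. Exchangeability of the rows gives, for every graph $\Phi$,
$$\mathbb E[W_eW^\Phi]=\sqrt k\;\mathbb E[x_eW^\Phi].\tag{18}$$

*Bounded moments.* Lemma 5 gives $\sqrt k\,|c_e|\le C\alpha(1+\max|W|)$. Also,
$$W_e^{2p-1}=(W'_e)^{2p-1}+O\big(k^{-1/2}(1+|W_e|)^{2p-2}\big).$$
Put $v_p=\mathbb E(1+|W_e|)^{2p}$. Since $\mathbb E(1+\max|W|)^{2p}\le d^2v_p$, equation (18) and Hölder's inequality give
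$$v_p\le C_p\big(\alpha d^{1/p}v_p+v_p^{1-1/p}\big).$$
For $p>1/\delta$, this forces $v_p=O(1)$.

*A recursion.* Write $G=e+\Phi$, and put $\mathfrak m'(G)=\mathbb E(W')^G$. Expanding (18) over subsets $F$ of the edges of $\Phi$ gives
$$\mathfrak m(G)=\sum_Fk^{(1-|F|)/2}\,\mathbb E\big[c_S(W')^{\Phi-F}\big],$$
where $S$ is the set of odd-degree vertices of $e+F$.

Insert (5) for $c_S$, using the empty diagram when $S=\varnothing$. An $S$-diagram $D$ with $v$ non-roots has $|S|/2+2v+h$ edges, for an integer $h\ge0$. Group the diagrams into orbits under the column permutations that fix the vertices of $G$. There are boundedly many orbits. If $D$ has $v'\le v$ vertices outside $G$, its orbit has $O(d^{v'})$ members and contributes
$$O(1)\;k^{-w/2}\,\alpha^{|S|/2+h+v}\,d^{v'-v}\;\mathfrak m'(\Phi-F+D),\tag{19}$$
where $w=|F|-1+|S|/2+h\ge0$.

The same orbit count shows that $\mathbb E[c_e(W')^{G'}]=O(k^{-1/2})$ for every fixed $G'$. Expanding $W^{G'}$ therefore gives $\mathfrak m(G')=\mathfrak m'(G')+O(1/k)$, so we may drop the prime in (19).

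Terms with $w\ge2$ or $v'<v$ are $O(1/k)$. In every term, $e(\Phi-F+D)\equiv e(G)+w\pmod2$. The terms with $w=0$ and $v'=v$ are of three kinds.

- $F$ is one edge parallel to $e$. If $e$ has multiplicity $m_e$ in $G$, these terms give $(m_e-1)\mathfrak m(G-2e)$.
- $F=\varnothing$ and $D=e$. This gives $-\big(\frac\alpha{1-\alpha}+O(1/d)\big)\mathfrak m(G)$.
- $F=\varnothing$, $h=0$ and $v\ge1$. Each root has degree one in $D$ and is joined to a new vertex. Thus $\Phi+D$ has an edge of multiplicity one.

We obtain
$$\mathfrak m(G)=(1-\alpha)(m_e-1)\,\mathfrak m(G-2e)+O\Big(\alpha\sum_{G_1}|\mathfrak m(G_1)|+k^{-1/2}\sum_{G_2}|\mathfrak m(G_2)|+\frac1k\Big).\tag{20}$$
The first term is absent when $m_e=1$. The sums contain boundedly many graphs of bounded size. Each $G_1$ has an edge of multiplicity one and satisfies $e(G_1)\equiv e(G)\pmod 2$. Each $G_2$ has the opposite parity.

*Solving the recursion.* First consider graphs with an edge of odd multiplicity. This class contains each $G_1$ and is preserved by removing two parallel edges. Induction on $i$, and for each $i$ on the number of edges, turns (20) into
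$$\mathfrak m(G)=O(\alpha^i+k^{-1/2}).$$
The case $i=0$ is the moment bound. Taking $i\ge1/\delta$ gives $\mathfrak m(G)=O(k^{-1/2})$. This covers every graph with $e(G)$ odd.

For $e(G)$ even, the $G_2$ terms are now $O(1/k)$. The same induction then gives $\mathfrak m(G)=O(1/k)$ whenever some multiplicity is odd. Finally, when all multiplicities are even, (20) becomes
$$\mathfrak m(G)=(1-\alpha)(m_e-1)\mathfrak m(G-2e)+O(1/k).$$
This is the Gaussian moment recursion. ∎

## 6. Proof of Theorem 1

We prove (16) by induction on $m$, obtaining the asymptotics along the way. It holds for $m=1$. Suppose it holds for $m=k<n$.

Let $H$ be uniform in $\mathcal H_k$, and take $K=P$, so that $s=1-\alpha$. Define
$$\mathcal G=\{H\text{ is regular and }\max|W|\le d^{\delta/8}\}.$$
By Propositions 10 and 11, $\mathcal G$ fails with negligible probability.

Put $z_i=[t^i]Z(t)$. A graph in (6) has $2i+h$ edges for some $h\ge0$. So on $\mathcal G$, we have $z_i=O(d^{-\delta i/2})$ for each fixed $i$. The Taylor coefficients of $\log Z$ then satisfy the same bounds. Exponentiating Lemma 3 with $\ell$ large gives
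$$Z(1)=\sum_{i\le\ell}z_i+O(d^{-10})\qquad\text{on }\mathcal G.$$
Since $|z_i|\le d^i$ always, removing the restriction to $\mathcal G$ changes $\mathbb Ez_i$ negligibly.

We have $z_0=1$ and, by (6), $z_1=O(d^{-10})$. For $i\ge2$, the graphs with $2i+h$ edges have total coefficient $O(\alpha^i(\alpha/\sqrt k)^h)$ in the variables $W$. By Proposition 11, those with $h\ge1$ contribute $O(\alpha^2/k)$ to $\mathbb Ez_i$. So do those with $h=0$ that have an edge of odd multiplicity.

The remaining graphs are obtained by doubling every edge of a 2-regular graph $G'$. Using $(2m-1)!!/(2m)!=2^{-m}/m!$, we find
$$\mathbb Ez_i=\frac{\zeta^i}{i!}\sum_{G'\text{ 2-regular on }[i]}\frac1{G'!}+O\Big(\frac{\alpha^2}k\Big),$$
where
$$\zeta=d\,u_4\cdot\frac{s^2k}{d^2}\cdot\frac{1-\alpha}2=-\frac\alpha{1-\alpha}.$$
A 2-regular graph is a disjoint union of cycles of length at least two. By the exponential formula, the main terms sum over all $i\ge0$ to
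$$\Theta_k:=\exp\Big(\sum_{m\ge2}\frac{\zeta^m}{2m}\Big)=(1-\alpha)^{1/2}\exp\Big(\frac\alpha{2(1-\alpha)}\Big).$$
The terms with $i>\ell$ contribute $O(\alpha^{\ell+1})=O(d^{-10})$. Corollary 8 now gives
$$\mathbb E\big[\nu_H(1)\mathbf 1_{\mathcal G}\big]=Q_k\Theta_k\big(1+O(k/d^2)\big).\tag{21}$$

Since $\Theta_k=1+o(1)$, this proves (16) for $m=k+1$. Propositions 10 and 11 therefore also apply to $\mathcal H_{k+1}$. They show that the first $k$ rows of a uniform element of $\mathcal H_{k+1}$ lie in $\mathcal G$, except with negligible probability. The number of such elements is $2^dN_k$ times the left side of (21). Hence
$$\frac{N_{k+1}}{N_k}=2^dQ_k\Theta_k\big(1+O(k/d^2)\big)\qquad(1\le k<n).$$
Multiply these identities, using $N_1=2^d$ and $\sum_{k=1}^{n-1}(2k-1)=(n-1)^2$. This gives (2), and hence Theorem 1. ∎
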